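\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bH}{\mathbb H}
\newcommand{\calj}{\mathcal J}
\newcommand{\frs}{\mathfrak s}
\newcommand{\m}{\mathfrak m}
\newcommand{\vi}{\mathbf i}
\newcommand{\ochi}{\overline{\chi}}

\title{Arithmetic genus and the width of lattice cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a rational homology sphere which is the link of a normal surface singularity of arithmetic genus $p_a$. The lattice cohomology of $M$ is the cohomology of the sublevel sets of a Riemann--Roch function. We prove that, in every $spin^c$--structure, these sets are contractible from level $p_a$ above the minimum on, and that no smaller number works. For the canonical $spin^c$--structure this answers the nonpositivity question: all sublevel sets of positive level are contractible. We also obtain the sharp vanishing $\bH^q_{red}=0$ for $q\geq p_a$.

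As a consequence, the grading of the Heegaard Floer homology of $M$ determines $p_a$, and $U^{p_a}$ annihilates $HF_{red}(M)$. If $M$ is an integral homology sphere, then the Milnor fillable contact structure has the smallest $\theta$--invariant among all strongly fillable contact structures on $M$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a connected negative definite plumbing tree of spheres, with lattice $L$ and plumbed 3--manifold $M$. Such manifolds are exactly the rational homology sphere links of normal surface singularities. A characteristic element $k$ defines the function $\chi_k(l)=-(l,l+k)/2$ on $L$. Let $\m_k$ be its minimum, and let $S_n(k)\subset L\otimes\R$ be the union of the unit cubes on whose vertices $\chi_k\leq n$. The cohomology groups of these spaces form N\'emethi's {\it lattice cohomology} $\bH^*(G,k)$ \cite{N05,N08}. It is related to the Heegaard Floer homology of $M$ by a spectral sequence of Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}, and Zemke proved that the two theories agree mod $2$ \cite{Z}.

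Write $K$ for the canonical cycle and $\chi=\chi_K$. The {\it arithmetic genus} \cite{W} is
$$p_a:=\max\{1-\chi(Z)\,:\,Z\in L,\ Z>0\}\geq 0.$$
The graph is rational if $p_a=0$ \cite{A}, and elliptic if $p_a=1$.

\subsection{}
We study the following problem: {\it for which pairs $(q,n)$ can $\widetilde H^q(S_n(k))$ be nonzero?}

N\'emethi showed that all these groups vanish exactly when $G$ is rational, and that they vanish for $q>0$ when $G$ is elliptic \cite{N05,N08}. He also proved that $S_n(K)$ is connected for $n\geq1$, for every $G$ \cite[\S 6]{N05}. The Reduction Theorem of L\'aszl\'o and N\'emethi \cite{LN} bounds $q$ by the number of `bad' vertices, but it does not bound $n$.

For the lattice cohomology of curve singularities, Kubasch, N\'emethi and Schefler proved the {\it Nonpositivity Theorem}: the sublevel sets of positive level are contractible \cite{KNS}. There the weight is built from a Hilbert function; see \cite{NS} for the general theory of such weights. The corresponding question for plumbing graphs asks whether $S_n(K)$ is contractible for $n\geq 1$. To our knowledge it has remained open, as has its analogue in the other $spin^c$--structures.

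\subsection{}
Our main result answers both questions at once (see \ref{th:main}).

\vspace{2mm}

\noindent{\bf Width Theorem.} {\it For every $k$, the space $S_n(k)$ is contractible if $n\geq \m_k+p_a$, and $H^q(S_n(k))=0$ if $q>n-\m_k$. Hence $\widetilde H^q(S_n(k))$ can be nonzero only in the triangle}
$$0\leq q\leq n-\m_k\leq p_a-1 .$$

\vspace{1mm}

For a non--rational graph $\m_K=1-p_a$, so the case $k=K$ is the nonpositivity statement. The theorem also gives $\bH^q_{red}(G,k)=0$ for $q\geq p_a$, of which the rational and elliptic vanishing theorems are the first two cases. Both bounds are sharp. The level $n-\m_k=p_a-1$ is reached for every non--rational graph, and for each value of $p_a$ there is a graph reaching all the points with $q=n-\m_k$.

\subsection{}
A link $M$ is an $L$--space if and only if $p_a=0$ \cite{N05,N17}. The Width Theorem extends this to a formula. For every non--rational $G$ (see \ref{th:HF})
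$$p_a=1+\tfrac12\max\{\,d(M,\frs)-D\ :\ \frs\in Spin^c(M),\ HF^-_{red,D}(M,\frs)\neq0\,\}.$$

It also constrains contact structures. The link carries a distinguished one, the Milnor fillable structure $\xi_{can}$ \cite{CNP}. Its Floer invariant was located in lattice cohomology by Bodn\'ar and Plamenevskaya \cite{BP}. For its $\theta$--invariant see \cite{BO}, and for fillable structures in the Seifert case see \cite{CM}. We prove in \ref{th:contact} that $\theta(\xi)\geq\theta(\xi_{can})$ for every strongly fillable $\xi$ with the same $spin^c$--structure as $\xi_{can}$. On an integral homology sphere this last condition is automatic.

\subsection{}
Part of the proof resembles an argument in \cite{LN}. There the rational part of the graph is contracted by Laufer--type steps $l\mapsto l\pm E_v$ which do not increase the weight. If no step is available, one adds up the resulting inequalities with the coefficients of a cycle, and the sum contradicts Artin's criterion \cite[\S 3.2, \S 4.4]{LN}.

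We run such a contraction on the whole graph, where it does get stuck. The summation then no longer gives a contradiction. It shows instead that the {\it opposite vertex} of the cube at which we are stuck has weight at most $\m_k+p_a$. A combinatorial lemma about forests shows that this is enough to continue.

Two ingredients are borrowed. Building a complex from the links of its vertices is the Morse theory of Bestvina and Brady \cite{BB}, and filtrations of lattice complexes by corners of cubes appear in \cite{GN}. A special case of our local complexes, with the dimension bound \ref{lem:forest}(b), was studied by Kim and Lew \cite{KL}.

\subsection{}
Section \ref{s:2} fixes the notation and recalls what we use from \cite{LN}. Section \ref{s:3} decomposes $S_n(k)$ into cones, studies their bases, and states the Width Theorem. The proof is in Section \ref{s:4}. Section \ref{s:5} contains the applications, and Section \ref{s:6} the example showing sharpness.

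\section{Review of lattice cohomology}\label{s:2}

\subsection{The weight functions.}
Let $\calj$ be the set of vertices of $G$ and $s=|\calj|$. The lattice $L$ has basis $\{E_v\}_{v\in\calj}$. For $u\neq v$ the number $(E_u,E_v)$ is $1$ if $u,v$ are adjacent and $0$ otherwise. We write $E_I=\sum_{v\in I}E_v$ and $E=E_\calj$, and we order $L$ coefficientwise.

The cycle $K$ is defined by $(K,E_v)=-(E_v,E_v)-2$. The characteristic elements are the $k=K+2y$ with $y$ in the dual lattice $L'$, and the classes $[k]=k+2L$ correspond to the $spin^c$--structures of $M$. The canonical one is $\frs_{can}=[-K]$. Note that $S_n(-k)=-S_n(k)$.

For $k=K+2y$ and $z,z'\in L$ one has $\chi_k(z)=\chi(z)-(z,y)$ and
\begin{equation}\label{eq:add}
\chi_k(z+z')=\chi_k(z)+\chi_k(z')-(z,z').
\end{equation}
In particular,
\begin{equation}\label{eq:step}
\begin{split}
\chi_k(z+E_v)-\chi_k(z)&=1-(z+y,E_v),\\
\chi_k(z-E_v)-\chi_k(z)&=1+(z+K+y,E_v).
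\end{split}
\end{equation}
Since $G$ is a tree, $\chi(E)=1$. For $x\in L$ we have $\chi_{k+2x}(z)=\chi_k(x+z)-\chi_k(x)$. Thus replacing $k$ by $k+2x$ translates the sets $S_n(k)$ and shifts their levels.

\subsection{The cohomology.}
The spaces $S_n(k)$ are finite cubical complexes. One sets
$$\bH^q(G,k)=\bigoplus_{n\geq\m_k}H^q(S_n(k),\Z),\qquad
\bH^q_{red}(G,k)=\bigoplus_{n\geq\m_k}\widetilde H^q(S_n(k),\Z),$$
and $U$ acts by restriction from level $n+1$ to level $n$.

For $k=K$ one may intersect all the $S_n(K)$ with the quadrant $\R^s_{\geq0}$ without changing their cohomology \cite{N08}, \cite[\S 2.6]{LN}. The origin is an isolated point of $S_0(K)\cap\R^s_{\geq 0}$, because $\chi(E_v)=1$. If $p_a\geq 1$, this set contains other points too. Therefore
\begin{equation}\label{eq:can}
p_a\geq1\quad\Longrightarrow\quad \m_K=1-p_a\ \text{ and $S_0(K)$ is disconnected}.
\end{equation}
If $p_a=0$, then $\m_K=0$.

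\subsection{The Reduction Theorem.}\label{ss:red}
We recall the case $k=K$ of \cite[\S 3]{LN}, which is used in Section \ref{s:6}. Vertices $v_1,\dots,v_\nu$ are {\it bad} if lowering their decorations makes the graph rational. For $\vi\in\Z_{\geq0}^\nu$ there is a unique minimal cycle $x(\vi)$ with coefficients $\vi$ at the bad vertices and with $(x(\vi),E_v)\leq0$ at all other vertices. It is effective, and it minimizes $\chi$ among the cycles with these coefficients at the bad vertices. The reduced weight $\ochi(\vi)=\chi(x(\vi))$ satisfies
\begin{equation}\label{eq:rec}
\ochi(0)=0,\qquad \ochi(\vi+1_j)-\ochi(\vi)=1-(x(\vi),E_{v_j}),
\end{equation}
where $1_j$ is the $j$--th basis vector. The theorem says that the cubical sublevel sets $\overline S_n\subset\R^\nu_{\geq0}$ of $\ochi$ have the same cohomology as the sets $S_n(K)$.

\section{The corner decomposition}\label{s:3}

\subsection{Complexes associated with forests.}
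Let $T$ be a finite forest, identified with its set of vertices.

\begin{definition}
A {\it forest function} on $T$ is a function on the subsets $I\subseteq T$ of the form
$$f(I)=\sum_{v\in I}a_v+\sum_{\text{edges }uv\subseteq I}\sigma_{uv},\qquad a_v\in\Z,\quad \sigma_{uv}\in\{\pm1\}.$$
The {\it increments} at $v$ are the numbers $f(I\cup v)-f(I)$ with $v\notin I$. We call $v$ {\it free} if all of them are $\leq0$. For an integer $j\geq0$ we define the simplicial complex
$$\Delta(f,j)=\{I\subseteq T\ :\ f(I')\leq j\ \text{ for every } I'\subseteq I\}.$$
\end{definition}

The complex $\Delta(f,j)$ always contains $\emptyset$. As usual, $\{\emptyset\}$ is regarded as the $(-1)$--sphere.

\begin{lemma}\label{lem:forest}
Let $f$ be a forest function on $T$, let $j\geq0$, and put $\Delta=\Delta(f,j)$.

(a) If some vertex is free, then $\Delta$ is a cone.

(b) If all $\sigma_{uv}=-1$, then $\widetilde H^{q-1}(\Delta)=0$ for $q>j$, with any coefficients.

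(c) If $T\neq\emptyset$ and $f(T)\leq j$, then $\Delta$ is contractible.
\end{lemma}

\begin{proof}
(a) If $v$ is free and $I\in\Delta$, then $I\cup v\in\Delta$.

We prove (b) and (c) by induction on $|T|$. Part (b) is clear for $T=\emptyset$. Part (c) is clear for $|T|=1$, where $\Delta$ is a point. By (a) we may assume that no vertex is free.

Choose a vertex $v$ of valency at most one. Its increments are $a_v$ and, if $v$ has a neighbour $u$, also $a_v+\sigma_{uv}$. These integers differ by one, and one of them is positive. Hence {\it all increments at $v$ are $\geq0$}.

Let $f_0$ be the restriction of $f$ to $T\setminus v$, and put $f_1(I)=f(I\cup v)-a_v$ for $I\subseteq T\setminus v$. Both are forest functions on $T\setminus v$, with the same signs $\sigma$ as $f$. The simplices of $\Delta$ not containing $v$ form $\Delta_0=\Delta(f_0,j)$. If $j<a_v$, then $\Delta=\Delta_0$. Suppose that $j\geq a_v$. Since the increments at $v$ are nonnegative, $I\cup v\in\Delta$ if and only if $f(I'\cup v)\leq j$ for all $I'\subseteq I$. So the link of $v$ is $\Delta_1=\Delta(f_1,j-a_v)$, and
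$$\Delta=\Delta_0\cup_{\Delta_1}\operatorname{Cone}(\Delta_1).$$

(b) Here $a_v$ is the largest increment at $v$, so $a_v\geq1$. If $q>j$, then $q-1>j-a_v$. By induction $\widetilde H^{q-1}(\Delta_0)=0$ and, when $j\geq a_v$, also $\widetilde H^{q-2}(\Delta_1)=0$. The exact sequence of the pair $(\Delta,\Delta_0)$ gives the claim.

(c) We have $f_0(T\setminus v)\leq f(T)\leq j$ and $f_1(T\setminus v)=f(T)-a_v\leq j-a_v$. By induction $\Delta_0$ is contractible, and so is $\Delta_1$ when $j\geq a_v$. Hence $\Delta$ is contractible.
\end{proof}

\subsection{Corners.}\label{ss:corner}
Fix $k$, an integer $n$, and a base point $x\in L$, not necessarily in $S_n(k)$. Distances from $x$ are measured by the sum of the absolute values of the coefficients. Every cube has a unique vertex farthest from $x$, which we call its {\it corner}.

For $l\in L$, let $T(l)$ be the subforest of $G$ spanned by the support of $l-x$. For $v\in T(l)$, let $\epsilon_v=\pm1$ be the sign of the $v$--th coefficient of $l-x$. The cubes with corner $l$ are those spanned at $l$ by the vectors $-\epsilon_vE_v$, $v\in I$, for the subsets $I\subseteq T(l)$. Define
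$$f_l(I)=\chi_k\Big(l-\sum_{v\in I}\epsilon_vE_v\Big)-\chi_k(l).$$
By (\ref{eq:add}) this is a forest function on $T(l)$, with $\sigma_{uv}=-\epsilon_u\epsilon_v$. If $\chi_k(l)\leq n$, put
$$\Delta(l)=\Delta(f_l,\,n-\chi_k(l)).$$
The cube with corner $l$ and directions $I$ lies in $S_n(k)$ exactly when $I\in\Delta(l)$.

\begin{lemma}\label{lem:corner}
List the lattice points of $S_n(k)$ as $l_1,l_2,\dots$ in order of non--decreasing distance from $x$. Let $X_i$ be the union of the cubes of $S_n(k)$ with corner among $l_1,\dots,l_i$, and put $X_0=\emptyset$. Then $X_i$ is obtained from $X_{i-1}$ by attaching a cone over a subcomplex homeomorphic to $\Delta(l_i)$.
\end{lemma}

\begin{proof}
Write $l=l_i$. The cubes of $S_n(k)$ with corner $l$ have union
$$C=\Big\{\,l-\sum_v t_v\epsilon_vE_v\ :\ t\in[0,1]^{T(l)},\ \operatorname{supp}(t)\in\Delta(l)\Big\}.$$
This is a cone with apex $l$ over $B=C\cap\{\max_v t_v=1\}$. The map $t\mapsto t/\sum_v t_v$ identifies $B$ with $\Delta(l)$.

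The set $B$ is the union of the cubes of $C$ which do not contain $l$. Their corners are strictly closer to $x$ than $l$, so $B\subseteq X_{i-1}$. No cube of $X_{i-1}$ contains $l$. Hence $C\cap X_{i-1}=B$.
\end{proof}

\subsection{The main statement.}

\begin{theorem}[Width Theorem]\label{th:main}
Let $G$ be a connected negative definite plumbing tree of spheres with arithmetic genus $p_a$, and let $k$ be any characteristic element.

(a) If $n\geq\m_k+p_a$, then $S_n(k)$ is contractible.

(b) If $q>n-\m_k$, then $H^q(S_n(k))=0$, with any coefficients.
\end{theorem}

\begin{corollary}\label{cor:main}
(a) (Nonpositivity) $S_n(K)$ is contractible for every $n\geq1$.

(b) $\bH^q_{red}(G,k)=0$ for $q\geq p_a$, and $U^{p_a-q}\,\bH^q_{red}(G,k)=0$ for $q<p_a$.

(c) $p_a$ is the smallest integer $g\geq0$ such that $S_n(k)$ is contractible for all $k$ and all $n\geq\m_k+g$.
\end{corollary}

\begin{proof}
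Parts (a) and (c) follow from the theorem and (\ref{eq:can}). For (b), note that $\bH^q_{red}(G,k)$ is supported in the levels $\m_k+q\leq n\leq\m_k+p_a-1$, and that $U$ lowers the level by one.
\end{proof}

\section{The proof of the Width Theorem}\label{s:4}

\subsection{The weight of the opposite vertex.}
We keep the notation of \ref{ss:corner}. A free vertex of $f_l$ gives a Laufer--type step towards $x$ which does not increase the weight anywhere on the cube $(l,T(l))$. The next statement describes what happens when there is no such step.

\begin{proposition}\label{prop:opp}
If $l\neq x$ and $f_l$ has no free vertex, then
$$\chi_k\Big(l-\sum_{v\in T(l)}\epsilon_vE_v\Big)\leq\chi_k(x)+p_a .$$
\end{proposition}

\begin{proof}
Replacing $k$ by $k+2x$, we may assume that $x=0$. Write $k=K+2y$. Let $T_+$ and $T_-$ be the sets of $v\in T(l)$ with $\epsilon_v=+1$ and $\epsilon_v=-1$ respectively. Then
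$$l=(A+E_{T_+})-(B+E_{T_-}),$$
where $A,B\geq0$, the support of $A$ lies in $T_+$, and the support of $B$ lies in $T_-$. We have to show that $\chi_k(A-B)\leq p_a$.

An edge inside $T_+$ or inside $T_-$ has $\sigma=-1$, and an edge joining $T_+$ to $T_-$ has $\sigma=+1$. So the largest increment at $v\in T_+$ is attained at $I=T_-$. It is the change of $\chi_k$ when $E_v$ is subtracted from $A+E_{T_+}-B$. Since $v$ is not free, this change is at least $1$, and (\ref{eq:step}) gives
\begin{equation}\label{eq:plus}
(A+E_{T_+}-B+K+y,\,E_v)\geq0\qquad(v\in T_+).
\end{equation}
Similarly, the largest increment at $v\in T_-$ is the change of $\chi_k$ when $E_v$ is added to $A-B-E_{T_-}$. Hence
\begin{equation}\label{eq:minus}
(A-B-E_{T_-}+y,\,E_v)\leq0\qquad(v\in T_-).
\end{equation}

Sum (\ref{eq:plus}) with the coefficients of $A$, and (\ref{eq:minus}) with the coefficients of $B$. This gives
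\begin{align*}
-(y,A)&\leq-2\chi(A)+(E_{T_+},A)-(A,B),\\
(y,B)&\leq (B,B)+(E_{T_-},B)-(A,B).
\end{align*}
By (\ref{eq:add}) we have $\chi(-B)=-\chi(B)-(B,B)$, and therefore
$$\chi_k(A-B)=\chi(A)-\chi(B)-(B,B)+(A,B)-(y,A)+(y,B).$$
Substituting the two inequalities, we get
$$\chi_k(A-B)\leq-\chi(A)-\chi(B)-(A,B)+(E_{T_+},A)+(E_{T_-},B).$$

Effective cycles with disjoint supports intersect nonnegatively. Thus $(A,B)\geq0$, $(E_{T_+},A)\leq(E,A)$ and $(E_{T_-},B)\leq(E,B)$. Using $\chi(E)=1$ and (\ref{eq:add}) once more, we conclude that
\begin{align*}
\chi_k(A-B)&\leq-\chi(A)-\chi(B)+(A,B)+(E,A+B)\\
&=1-\chi(E+A+B)\ \leq\ p_a .\qedhere
\end{align*}
\end{proof}

\subsection{Contractibility.}
We prove \ref{th:main}(a). Choose $x$ with $\chi_k(x)=\m_k$, and let $n\geq\m_k+p_a$. In Lemma \ref{lem:corner} we have $l_1=x$, and $X_1$ is a point.

Let $l\neq x$ be a lattice point of $S_n(k)$. If $f_l$ has a free vertex, then $\Delta(l)$ is contractible by \ref{lem:forest}(a). Otherwise Proposition \ref{prop:opp} gives
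$$f_l(T(l))\leq\m_k+p_a-\chi_k(l)\leq n-\chi_k(l),$$
and $\Delta(l)$ is contractible by \ref{lem:forest}(c).

Attaching a cone over a contractible subcomplex does not change the homotopy type. So all the $X_i$ with $i\geq1$ are contractible, and the last of them is $S_n(k)$.

\subsection{The vanishing line.}
We prove \ref{th:main}(b). This time choose $x$ so that each of its coefficients exceeds the corresponding coefficient of every point of $S_n(k)$. Then all $\epsilon_v=-1$, so all $\sigma_{uv}=-1$. By Lemmas \ref{lem:corner} and \ref{lem:forest}(b),
$$H^q(X_i,X_{i-1})\cong\widetilde H^{q-1}(\Delta(l_i))=0\qquad\text{for } q>n-\chi_k(l_i).$$
If $q>n-\m_k$, this holds for every $i$, and hence $H^q(S_n(k))=0$. \qed

\section{Application. Heegaard Floer homology and contact structures}\label{s:5}

\subsection{The grading of $HF^-$.}
We work over $\F=\Z/2$, and we place the top generator of $HF^-(S^3)=\F[U]$ in degree $0$. As a graded module, $HF^-(M,\frs)$ is the direct sum of a copy of $\F[U]$, generated in degree $d(M,\frs)$, and of the $U$--torsion submodule $HF^-_{red}(M,\frs)$. We use two known facts.

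(i) \cite[Theorem 1.1]{OSS} There is a spectral sequence converging to $HF^-(M,[k])$, with
$$E_2=\bigoplus_{q,n}H_q(S_n(k),\F).$$
The summand indexed by $(q,n)$ has Maslov degree $(k^2+s)/4-2n+q$. The differential $d_r$ lowers the Maslov degree by $1$ and lowers $q$ by $r$. (The completion used in \cite{OSS} does not affect the individual graded pieces.)

(ii) \cite[\S 9]{OS03} For every $k'\in[k]$, the cobordism map of the plumbed 4--manifold produces a non--torsion element of $HF^-(M,[k])$ of degree $(k'^2+s)/4$.

\begin{theorem}\label{th:HF}
Let $\frs$ be any $spin^c$--structure of $M$.

(a) $HF^-_{red}(M,\frs)$ is supported in the degrees $D$ with
$$d(M,\frs)-2(p_a-1)\leq D\leq d(M,\frs).$$
In particular, $U^{p_a}HF^-_{red}(M)=0$.

(b) If $p_a\geq1$, then $HF^-_{red}(M,\frs_{can})$ is nonzero in degree
$$d(M,\frs_{can})-2(p_a-1)=(K^2+s)/4 .$$
\end{theorem}

\begin{proof}
Let $\frs=[k]$ and put $D_k=(k^2+s)/4-2\m_k$. The summand $(q,n)$ of $E_2$ has degree $D_k-2(n-\m_k)+q$. By \ref{th:main}(b) it vanishes unless $q\leq n-\m_k$. So $E_2$, and hence $HF^-(M,\frs)$, vanishes in degrees above $D_k$.

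Since $(k+2l)^2=k^2-8\chi_k(l)$, fact (ii) gives a non--torsion element of degree $D_k$. Thus $d(M,\frs)=D_k$. (This formula for $d$ is known; see \cite{Z,Kh}.)

By \ref{th:main}(a), in a degree $D<D_k-2(p_a-1)$ only contractible spaces $S_n(k)$ contribute to $E_2$. Hence $E_2$ has dimension $1$ in degree $D$ if $D_k-D$ is a nonnegative even integer, and dimension $0$ otherwise. The summand $\F[U]$ already accounts for these dimensions, so there is no torsion in degree $D$. This proves (a).

For (b) take $k=-K$. By (\ref{eq:can}) we have $D_k-2(p_a-1)=(K^2+s)/4$. In this degree $E_2$ equals $H_0(S_0(k),\F)$, which has dimension at least $2$. These classes have $q=0$, so they support no differential. A differential hitting them would start from a group $H_{2n+1}(S_n(k),\F)$ with $2n+1\geq2$. Then $n\geq1$, and this group is zero by \ref{cor:main}(a). So $HF^-(M,\frs_{can})$ has dimension at least $2$ in degree $(K^2+s)/4$, and it contains torsion there.
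\end{proof}

This proves the formula for $p_a$ stated in the introduction. For example, $G$ is elliptic if and only if $HF^-_{red}(M)\neq0$ and each $HF^-_{red}(M,\frs)$ is concentrated in degree $d(M,\frs)$. If $M$ is a non--rational integral homology sphere link, then $K^2+s$ is four times the lowest degree of $HF^-_{red}(M)$.

\subsection{The Milnor fillable contact structure.}
Let $\xi$ be a positive cooriented contact structure on $M$, with $spin^c$--structure $\frs_\xi$. Gompf's invariant \cite{Go} is
$$\theta(\xi)=c_1(W)^2-2e(W)-3\sigma(W),$$
where $W$ is any almost complex 4--manifold bounded by $(M,\xi)$, and $e$ and $\sigma$ denote the Euler characteristic and the signature. Taking the resolution for $W$, we get $\frs_{\xi_{can}}=\frs_{can}$ and $\theta(\xi_{can})=K^2+s-2$.

The Ozsv\'ath--Szab\'o invariant $c^+(\xi)\in HF^+(-M,\frs_\xi)$ has degree $-(\theta(\xi)+2)/4$ and is annihilated by $U$ \cite{OS05}. It is nonzero if $\xi$ is strongly symplectically fillable \cite{Gh}.

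\begin{theorem}\label{th:contact}
If $c^+(\xi)\neq0$, then
$$0\leq d(M,\frs_\xi)-\frac{\theta(\xi)+2}{4}\leq\max\{0,\,2p_a-2\},$$
and the upper bound is attained by $\xi_{can}$. In particular, if moreover $\frs_\xi=\frs_{can}$, then $\theta(\xi)\geq\theta(\xi_{can})$.
\end{theorem}

\begin{proof}
Put $D=(\theta(\xi)+2)/4$. The group $HF^+_{-D}(-M,\frs_\xi)$ is dual to $HF^-_D(M,\frs_\xi)$, compatibly with $U$ \cite{OS04,OS03}. So $c^+(\xi)$ is a nonzero functional on the degree $D$ part of $HF^-/U\,HF^-$. Hence either $D=d(M,\frs_\xi)$, or $HF^-_{red}(M,\frs_\xi)$ is nonzero in degree $D$. The inequalities now follow from \ref{th:HF}(a).

For $\xi_{can}$ the middle term equals $-2\m_K=\max\{0,2p_a-2\}$.
\end{proof}

\begin{corollary}
Let $M$ be an integral homology sphere link of a normal surface singularity. Every strong symplectic filling $W$ of any contact structure on $M$ satisfies
$$c_1(W)^2-2e(W)-3\sigma(W)\geq K^2+s-2 .$$
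\end{corollary}

When $H_1(M)\neq0$, Theorem \ref{th:contact} bounds $\theta$ in each $spin^c$--structure separately. We do not claim that $\xi_{can}$ minimizes $\theta$ across different $spin^c$--structures.

\section{Example}\label{s:6}

Fix $p\geq1$. Let $\Gamma$ be the star--shaped graph with central vertex $-1$ and three legs $(-2)$, $(-3)$ and $(-7,-2)$, each read from the centre. It is the graph of $\Sigma(2,3,13)$. Take $p$ copies of $\Gamma$, and join the end of the third leg of each copy to one new vertex $w$ with decoration $-N$. For large $N$ the resulting tree $G_p$ is negative definite. We show that, for large $N$,
$$p_a(G_p)=p\qquad\text{and}\qquad \widetilde H^q(S_{\m_K+q}(K))\neq0\quad\text{for all } 0\leq q\leq p-1.$$
Thus Theorem \ref{th:main}(b) is sharp, and so is the vanishing in \ref{cor:main}(b).

The $p$ central vertices are bad. Indeed, after lowering their decorations to $-3$ we have $(E,E_v)\leq0$ for all $v$, and such a tree is rational. So we can apply \ref{ss:red}.

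The number $N$ enters $\chi$ only through the term $\chi(cE_w)=c+Nc(c-1)/2$, which is non--decreasing in $N$. Hence there is a box $[0,R]^p$, with $R\geq8$ independent of the large number $N$, which contains every $\vi$ with $\ochi(\vi)\leq0$.

Let $\vi\neq0$ be in this box. Since $G_p$ is connected, the coefficient of $x(\vi)$ at $w$ is positive. For large $N$ the value $1$ is compatible with $(x(\vi),E_w)\leq0$, so this coefficient is $1$. Solving the remaining inequalities on the legs, the three neighbours of the $j$--th centre get the coefficients $\lceil i_j/2\rceil$, $\lceil i_j/3\rceil$ and $\lceil(2i_j+1)/13\rceil$. By (\ref{eq:rec}),
$$\ochi(\vi)=1+\sum_{j=1}^p\tau(i_j),$$
where $\tau(0)=0$ and
$$\tau(i+1)-\tau(i)=1+i-\lceil i/2\rceil-\lceil i/3\rceil-\lceil(2i+1)/13\rceil .$$
This difference is $-1$ for $i=1,7,13$, it is $1$ for $i=6,12,18$, it is $0$ for the other $i\leq18$, and it is nonnegative for $i\geq19$. Therefore
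$$\min\tau=-1,\qquad \tau(6)=\tau(8)=-1,\qquad\tau(7)=0 .$$
So $\m_K=1-p$ and $p_a=p$.

Now let $0\leq q\leq p-1$ and $n=1-p+q$. On the lattice points of the box
$$\Pi=[6,8]^{q+1}\times\{6\}^{p-q-1}$$
the weight is $1-p+\#\{j:i_j=7\}$. Hence the $q$--sphere $\partial\Pi$ lies in $\overline S_n$. On the other hand, every lattice point whose first $q+1$ coordinates equal $7$ has weight greater than $n$. So the projection to these coordinates maps $\overline S_n$ into $\R^{q+1}\setminus\{(7,\dots,7)\}$, and its restriction to $\partial\Pi$ is a homotopy equivalence. Thus $\widetilde H^q(\overline S_n)\neq0$, and the Reduction Theorem gives $\widetilde H^q(S_n(K))\neq0$.

\end{document}
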